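\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{thmb}{Theorem}
\newtheorem*{conjectureb}{Conjecture}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem*{remarkb}{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\conn}{\leftrightarrow}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Aut}{Aut}

\title[A Universal Tail Bound for Critical Percolation]{Critical Percolation Clusters on Unimodular Transitive Graphs of Superquadratic Growth Obey a Universal Tail Bound}
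\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are absolute constants $c,C>0$ such that, on every unimodular transitive graph of degree $\Delta$ and superquadratic volume growth, the critical percolation cluster of a vertex has at least $\Delta n$ vertices with probability at most $C\exp(-c\sqrt{\log n})$. For these graphs this gives quantitative forms of the absence of percolation at criticality and of the locality of the critical probability. A single argument covers polynomial, intermediate and exponential growth. Its main ingredient is a two-arm estimate for pairs of vertices in which their distance plays no role.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, locally finite simple graph. \textbf{Bernoulli bond percolation} is the random subgraph $\omega$ of $G$ in which the edges are open independently with probability $p$. We write $\P_p$ for its law, $K_x$ for the \textbf{cluster} of $x$ (the vertex set of its component in $\omega$), and $x\conn y$ if $y\in K_x$. Fix a vertex $o$. The \textbf{percolation probability} and the \textbf{critical probability} are
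\[
\theta(p)=\P_p(|K_o|=\infty),\qquad p_c=p_c(G)=\sup\{p:\theta(p)=0\}.
\]
The graph is \textbf{transitive} if $\Aut(G)$ has one orbit on $V$, and \textbf{quasi-transitive} if it has finitely many. Much of the work on percolation in this setting has been directed at the following problem from \cite{BS96}.

\begin{conjectureb}[Benjamini and Schramm]
Every quasi-transitive graph with $p_c<1$ satisfies $\theta(p_c)=0$.
\end{conjectureb}

Hutchcroft \cite{Hut16}, building on \cite{BLPS99,Timar06}, settled the case of exponential growth. In 2026 the case of $\Z^d$ was obtained from a proof \cite{Leder26} of an inequality proposed by Kozma and Nitzan \cite{KN24}, and a manuscript of OpenAI \cite{OAIa} treats all quasi-transitive graphs. Wu and Yang \cite{WY26} then gave a short proof for $\Z^d$ with $d\geq3$.

The conjecture says only that $\P_{p_c}(|K_o|\geq n)$ tends to zero. The next question is how fast, and a power law is expected. Rates have been obtained one class of graphs at a time. The tail is of order $n^{-1/2}$ on nonunimodular graphs \cite{Hut20b} and on nonamenable graphs \cite{OAIb}. On unimodular graphs of exponential growth there is a power-law bound whose exponent depends on the growth rate \cite{Hut20a}. A weaker bound holds under a stretched-exponential estimate on return probabilities \cite{HH21}. Polynomial decay on $\Z^d$ was proved very recently \cite{Poly26}. We know of no published rate for Cayley graphs of the Heisenberg group or of a general group of intermediate growth.

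In this note we prove a bound whose constants do not depend on the graph. Let $B(r)$ be the ball of radius $r$ about $o$, and say that $G$ has \textbf{superquadratic growth} if $|B(r)|/r^2$ is unbounded. By the theorems of Gromov and Trofimov, the only infinite transitive graphs without this property are those quasi-isometric to $\Z$ or $\Z^2$. A transitive graph is \textbf{unimodular} if it satisfies the mass-transport principle: $\sum_xF(o,x)=\sum_xF(x,o)$ for every $F:V^2\to[0,\infty]$ that is invariant under the diagonal action of $\Aut(G)$. All Cayley graphs and all amenable transitive graphs are unimodular \cite[Chapter 8]{LP16}.

\begin{thm}\label{thm:main}
There are absolute constants $c,C>0$ such that every unimodular transitive graph of degree $\Delta$ and superquadratic growth satisfies
\[
\P_{p_c}\bigl(|K_o|\geq n\bigr)\leq C\exp\Bigl(-c\sqrt{\log (n/\Delta)}\Bigr)\qquad\text{for all }n\geq\Delta.
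\]
\end{thm}

By \cite{Hut20b}, the same bound holds on nonunimodular transitive graphs if $C$ is allowed to depend on the graph. Our proof uses neither the Kozma--Nitzan inequality nor any previously known case of the conjecture.

We deduce Theorem~\ref{thm:main} from an inequality of Wu and Yang \cite{WY26}, a growth theorem of Tessera and Tointon \cite{TT24}, and the new two-arm estimate below. For $n\geq1$, let
\[
h_n(x,y)=\P_p\bigl(K_x\neq K_y,\ |K_x|\geq n,\ |K_y|\geq n\bigr).
\]

\begin{thm}\label{thm:twoarm}
Let $G$ be a unimodular transitive graph, let $0<p<p_c$, and let $m,n\geq1$. Then
\begin{equation}\label{eq:twoarm}
\sum_{y\in V}\E_p\Bigl[\one(o\conn y)\,e^{-|K_o|/m}\Bigr]\,h_n(o,y)\leq \frac{62}{\sqrt n}\;\E_p\Bigl[|K_o|^3e^{-|K_o|/m}\Bigr]^{1/2}.
\end{equation}
Moreover, $h_n(x,y)\leq 88/\sqrt{pn}$ whenever $x$ and $y$ are neighbours.
\end{thm}

The bound for neighbours is a form of Hutchcroft's two-ghost inequality \cite{Hut20a}, which descends from the work of Aizenman, Kesten, and Newman \cite{AKN87}. The usual way to pass from neighbours to distant vertices is to open a path between them. This costs a factor that is exponential in their distance in general, and a power of the volume of a surrounding box in the work of Cerf \cite{Cerf15}. No such factor appears in \eqref{eq:twoarm}. Up to a factor depending on the probability that $|K_o|$ is of order $m$, it says that $h_n(o,y)$ is at most of order $\sqrt{m/n}$ when $y$ is a typical vertex of an independent cluster of size about $m$, \emph{whatever the shape of that cluster}. This is why we do not need to distinguish between types of growth.

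\begin{remarkb}
Theorem~\ref{thm:main} falls short of the expected power law, and it is weaker than the bounds quoted above on the classes of graphs where those give a power law. It also does not cover quadratic growth. The rescaling of $n$ by $\Delta$ cannot be removed: on the Cartesian product of $\Z^3$ with a large complete graph, the complete graphs contain giant components at $p_c$.
\end{remarkb}

Theorem~\ref{thm:main} has the following consequences. The second gives a rate, within our class of graphs, in Schramm's locality conjecture, which was proved by Easo and Hutchcroft \cite{EH23}.

\begin{corollary}\label{cor:main}
There are absolute constants $c,C>0$ such that the following hold for all unimodular transitive graphs $G$ and $G'$ of degree $\Delta$ and superquadratic growth.
\begin{enumerate}
\item If $p=(1+\delta)p_c(G)\leq1$ with $0<\delta\leq1/\Delta$, then
\[
\theta(p)\leq C\exp\Bigl(-c\sqrt{\log(1/(\Delta\delta))}\Bigr).
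\]
\item If $G$ and $G'$ have isomorphic rooted balls of radius $r\geq\Delta$, then
\[
1-\frac{p_c(G)}{p_c(G')}\leq C\exp\Bigl(-c\sqrt{\log(r/\Delta)}\Bigr).
\]
\end{enumerate}
\end{corollary}

\section{Proof}

We use the Harris inequality, the BK inequality \cite{BK85}, and the following three results.

\begin{thmb}[Aizenman and Barsky \cite{AB87}; Duminil-Copin and Tassion \cite{DCT16}]
Let $G$ be transitive. Then $\E_p|K_o|<\infty$ for $p<p_c$, and $\theta(p)\geq(p-p_c)/p$ for $p>p_c$.
\end{thmb}

\begin{thmb}[Tessera and Tointon {\cite[Section 7.2]{TT24}}]
There is an absolute constant $a>0$ such that every connected, locally finite transitive graph of superquadratic growth satisfies $|B(r)|\geq a r^3|B(1)|$ for all integers $r\geq1$.
\end{thmb}

This is the contrapositive of the case $d=2$ of their structure theorem. If the inequality fails for some $r$, that theorem gives a quotient of the graph with finite fibres on which an abelian group with at most two generators acts with finitely many orbits, so that the growth is at most quadratic.

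For the third result, fix $n\geq1$ and call a cluster \textbf{large} if it has at least $n$ vertices. For finite sets of vertices $X,Y,S$, let $\mathcal D(X,Y)$ be the event that there are two distinct large clusters, the first meeting $X$ and the second meeting $Y$. Let $\mathcal N(S)$ be the event that no large cluster meets $S$. Put $h_n(X,Y)=\P(\mathcal D(X,Y))$ and $\rho(S)=1-\P(\mathcal N(S))$.

\begin{thmb}[Wu and Yang {\cite[(3.1)]{WY26}}]
For independent bond percolation on any finite graph,
\[
\P\bigl(\mathcal D(X,Y)\cap\mathcal N(S)\bigr)\leq\P(\mathcal N(S))^{1/3}\,\P(\mathcal D(X,Y)).
\]
\end{thmb}

By exhaustion, this also holds on $G$ when $p<p_c$. On $\mathcal D(X,Y)\setminus\mathcal N(S)$ one of $\mathcal D(X,S)$ and $\mathcal D(S,Y)$ occurs. Hence, as in \cite{WY26},
\begin{equation}\label{eq:WY}
\Bigl(1-(1-\rho(S))^{1/3}\Bigr)\,h_n(X,Y)\leq h_n(X,S)+h_n(S,Y).
\end{equation}

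For $k\geq1$, the \textbf{ghost field} $\cG_k$ is the random set that contains each vertex with probability $1-e^{-1/k}$, independently of the other vertices and of $\omega$. The next lemma is used in the proofs of both theorems.

\begin{lem}\label{lem:ghost}
Let $G$ be any graph, let $p<p_c$, and let $k\geq1$. Then
\[
\sum_{x\in V}\Cov\bigl(\one(o\conn\cG_k),\one(x\conn\cG_k)\bigr)\leq4k,
\]
and each term of the sum is nonnegative.
\end{lem}

\begin{proof}
Nonnegativity is the Harris inequality. Add a new vertex $\partial$, and join it to every vertex of $G$ by one red and one blue edge, each open with probability $1-e^{-1/(2k)}$. We may take $\cG_k$ to be the set of vertices with an open edge to $\partial$.

By the BK inequality, the $x$-th covariance is at most the probability that $o$ and $x$ are both connected to $\partial$, but not by edge-disjoint paths. On this event, Menger's theorem gives an open edge $e$ that separates both $o$ and $x$ from $\partial$. Then $x$ belongs to the open component $A_e$ of $o$ after $e$ is removed. The open edges separating $o$ from $\partial$ lie on a common simple path, so the sets $A_e$ are nested. The sum of covariances is therefore at most $\E L$, where $L$ is the size of the largest $A_e$, and $L=0$ if $o$ is not connected to $\partial$ or there is no separating edge.

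Suppose that $K_o$ is incident to an open red edge. Then each $A_e$ is incident to no open blue edge, and is one of the corresponding nested sets in the configuration with the blue edges deleted. Condition on that configuration. If $L\geq t$, then the smallest of its nested sets of size at least $t$ is incident to no open blue edge, and this has conditional probability at most $e^{-t/(2k)}$. So this case contributes at most $\sum_{t\geq1}e^{-t/(2k)}\leq2k$ to $\E L$. The case in which $K_o$ is incident to an open blue edge is symmetric.
\end{proof}

The plan for Theorem~\ref{thm:main} is as follows. We choose a scale $n$ at which the tail is as heavy as possible relative to the claimed bound. Theorem~\ref{thm:twoarm} provides an auxiliary graph $\Gamma$ of large degree along whose edges $h_n$ is small. We then use \eqref{eq:WY} three times to show that $h_n$ stays small across a $\Gamma$-ball with many more than $n$ vertices. This is impossible, since such a ball contains many clusters of size about $n$. The bisection in Claim~\ref{cl:bisect} and the count in Step 4 are adapted from \cite{WY26}. As in \cite{Hut16}, we work at $p<p_c$ and pass to the limit at the end.

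\begin{proof}[Proof of Theorem~\ref{thm:main} given Theorem~\ref{thm:twoarm}]
Recall that $p_c\geq1/(\Delta-1)$, and fix $p\in[1/\Delta,p_c)$. For $j\geq0$ put
\[
s_j=2^j\Delta,\qquad t_j=\P_p(|K_o|\geq s_j),\qquad d_j=t_j-t_{j+1}.
\]
Set $\alpha=1/2000$ and $\gamma=2\alpha^2=5\cdot10^{-7}$. We will show that
\begin{equation}\label{eq:goal}
t_j\leq C_0\,2^{-\alpha\sqrt j}\qquad\text{for all }j\geq0,
\end{equation}
where $C_0$ is an absolute constant. Each $t_j$ is a polynomial in $p$, so \eqref{eq:goal} then holds at $p_c$ too, and the theorem follows.

\medskip\noindent\emph{Step 1: Choice of scales.}
Suppose that \eqref{eq:goal} fails. Since $\E_p|K_o|<\infty$, the quantity $t_j2^{\alpha\sqrt j}$ attains its maximum at some $j=N$, and this maximum exceeds $C_0$. Put
\[
n=s_N,\qquad b=\lceil\alpha\sqrt N\rceil,\qquad \eps=2^{-b}.
\]
We have $2^{\alpha\sqrt N}>C_0$. By taking $C_0$ large, we may therefore assume that $N$ exceeds any given absolute constant, and that $\eps$ is smaller than any given absolute constant. We do this without further comment. In particular $b\leq2\alpha\sqrt N$, $1000b\leq N$, and $N\eps\leq1$.

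The choice of $N$ gives
\begin{equation}\label{eq:top}
t_N\geq\eps,\qquad d_N\geq t_N\bigl(1-2^{-\alpha(\sqrt{N+1}-\sqrt N)}\bigr)\geq\eps^2.
\end{equation}
Since $\sqrt N-\sqrt j\leq(N-j)/\sqrt N$ and $\alpha/\sqrt N\leq\gamma/b$, it also gives
\begin{equation}\label{eq:regular}
t_j\leq 2^{\gamma(N-j)/b}\,t_N\qquad\text{for }0\leq j\leq N.
\end{equation}

Let $i$ be the largest integer in $[0,N-1000b]$ with $d_i\geq\eps^3$, and let $i=0$ if there is none. Put
\[
m=s_i,\qquad M=N-i\geq1000b,
\]
so that $n=2^Mm$. In either case $d_j<\eps^3$ for $i<j\leq N-1000b$. Thus \eqref{eq:top} and \eqref{eq:regular} yield
\begin{equation}\label{eq:flat}
t_{i+1}\leq t_{N-1000b}+N\eps^3\leq\bigl(2^{1000\gamma}+\eps\bigr)t_N\leq1.001\,t_N.
\end{equation}

\medskip\noindent\emph{Step 2: The auxiliary graph.}
Let $\eta=\eps^{-4}2^{-M/2}$. Since $p\geq1/\Delta$, Theorem~\ref{thm:twoarm} shows that neighbours $x,y$ in $G$ satisfy
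\[
h_n(x,y)\leq88\sqrt{\Delta/n}=88\cdot2^{-N/2}\leq\eta.
\]

We claim that at least $\eps^4m$ vertices $y$ satisfy $h_n(o,y)\leq\eta$. If $i=0$, the $\Delta=m$ neighbours of $o$ suffice. Otherwise $d_i\geq\eps^3$. Let $\tau(y)=\E_p[\one(o\conn y)e^{-|K_o|/m}]$. We have $te^{-t}\geq1/4$ for $t\in[1,2]$ and $t^3e^{-t}\leq27e^{-3}$ for $t\geq0$. Together with \eqref{eq:twoarm}, these give
\[
\sum_y\tau(y)\geq\frac{\eps^3m}4
\qquad\text{and}\qquad
\sum_y\tau(y)h_n(o,y)\leq72\,m\,2^{-M/2}.
\]
The vertices with $h_n(o,y)>\eta$ therefore contribute at most $72\eps^4m$ to the first sum. The remaining vertices contribute at least $\eps^4m$, and the claim follows because $\tau\leq1$.

Choose $R\geq1$ such that at least $\eps^4m$ of these vertices lie in $B(R)$. Let $\Gamma$ be the graph on $V$ in which distinct vertices $x,y$ are adjacent if $d_G(x,y)\leq R$ and $h_n(x,y)\leq\eta$. It is locally finite, is invariant under $\Aut(G)$, and contains $G$. Hence it is connected and transitive, with superquadratic growth. Writing $B_\Gamma(r)$ for its balls about $o$, we obtain from the theorem of Tessera and Tointon that
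\begin{equation}\label{eq:growth}
|B_\Gamma(1)|\geq\eps^4m\qquad\text{and}\qquad|B_\Gamma(r)|\geq\eps^5mr^3\quad\text{for all integers }r\geq1.
\end{equation}
Define
\[
h^*(r)=\max\{h_n(x,y):d_\Gamma(x,y)\leq r\},
\]
so that $h^*(1)\leq\eta$.

\medskip\noindent\emph{Step 3: Extending the range.}
We first find small sets that are likely to meet a large cluster.

\begin{claim}\label{cl:seed}
Let $0\leq j\leq N-3b$ and suppose that $|B_\Gamma(r)|\geq\eps^{-5}s_j$. Then there is a set $S$ with $o\in S\subseteq B_\Gamma(r)$ such that $|S|\leq\eps^{-3}$ and $\rho(S)\geq0.999\,(t_N/t_j)^2$.
\end{claim}

Indeed, let $k=\eps^{-2}s_j$. Since $t_j\geq t_N\geq\eps$,
\[
\P(o\conn\cG_k)\leq t_j+s_j/k\leq(1+\eps)t_j.
\]
Also $n/k\geq1/\eps$. So, given $\omega$, any two large clusters (equal or not) both meet $\cG_k$ with probability at least $1-2e^{-1/\eps}\geq1-\eps$. Let $x$ and $y$ be independent uniform vertices of $B_\Gamma(r)$. By Lemma~\ref{lem:ghost} and transitivity,
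\[
\P(K_x\text{ and }K_y\text{ are large})\leq\frac1{1-\eps}\Bigl((1+\eps)^2t_j^2+\frac{4k}{|B_\Gamma(r)|}\Bigr)\leq(1+10\eps)t_j^2,
\]
where we used $k/|B_\Gamma(r)|\leq\eps^3\leq\eps t_j^2$.

Now sample $q=\eps^{-2}$ independent uniform vertices of $B_\Gamma(r)$, and let $Z$ be the number of samples that lie in large clusters. Then $\E Z=qt_N$ and
\[
\E Z^2\leq qt_N+(1+10\eps)q^2t_j^2\leq(1+11\eps)q^2t_j^2.
\]
By the Cauchy--Schwarz inequality, $\P(Z>0)\geq0.999(t_N/t_j)^2$. The same bound holds conditionally on some value of the sample. Adding $o$ to that sample proves Claim~\ref{cl:seed}.

\begin{claim}\label{cl:bisect}
Suppose that $o\in S\subseteq B_\Gamma(r)$, where $r\geq0$, and let $\lambda(S)=2/\bigl(1-(1-\rho(S))^{1/3}\bigr)$. Then $\lambda(S)\leq6/\rho(S)$, and
\[
h^*(2^l)\leq\lambda(S)^l\,|S|^2\,h^*(2r+1)\qquad\text{for every integer }l\geq0.
\]
\end{claim}

The first inequality follows from $(1-\rho)^{1/3}\leq1-\rho/3$. For the second, let $H(\ell)$ be the supremum of $h_n(gS,g'S)$ over all $g,g'\in\Aut(G)$ with $d_\Gamma(go,g'o)\leq\ell$. Since $o\in S$, we have $h^*(\ell)\leq H(\ell)$. A union bound gives $H(1)\leq|S|^2h^*(2r+1)$. If $d_\Gamma(go,g'o)\leq2\ell$, we can choose $g''\in\Aut(G)$ such that $g''o$ is within $\Gamma$-distance $\ell$ of both $go$ and $g'o$. Applying \eqref{eq:WY} with middle set $g''S$ gives $H(2\ell)\leq\lambda(S)H(\ell)$. This proves Claim~\ref{cl:bisect}.

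\medskip
We apply Claim~\ref{cl:bisect} to three sets, each likelier than the last to meet a large cluster. The first is $S_0=\{o\}$. It has $\rho(S_0)=t_N\geq\eps$, so that
\begin{equation}\label{eq:first}
h^*(3)\leq h^*(4)\leq(6/\eps)^2\eta\leq\eps^{-7}2^{-M/2}.
\end{equation}

The second is a set $S_1$ with $o\in S_1\subseteq B_\Gamma(1)$ and $|S_1|\leq\eps^{-3}$, such that
\begin{equation}\label{eq:rho1}
\rho(S_1)\geq2^{-1-4\gamma M/b}.
\end{equation}
If $i\geq9b$, then \eqref{eq:growth} allows us to use Claim~\ref{cl:seed} with $r=1$ and $j=i-9b$. In this case $N-j\leq2M$, so \eqref{eq:rho1} follows from \eqref{eq:regular}. If $i<9b$, we take $S_1=\{o\}$. In this case $M\geq N/2$, so $b^2\leq2\gamma N\leq4\gamma M$, and \eqref{eq:rho1} follows from $t_N\geq2^{-b}$. In both cases $\lambda(S_1)\leq2^{4+4\gamma M/b}$. Claim~\ref{cl:bisect} and \eqref{eq:first} now give
\begin{equation}\label{eq:second}
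h^*(2^{5b})\leq\eps^{-20}2^{20\gamma M}\cdot\eps^{-6}\cdot h^*(3)\leq\eps^{-33}\,2^{(20\gamma-1/2)M}.
\end{equation}

For the third set, let $r=2^{4b}$. By \eqref{eq:growth} we have $|B_\Gamma(r)|\geq\eps^{-7}m\geq\eps^{-5}s_{i+1}$. Claim~\ref{cl:seed} with $j=i+1$, together with \eqref{eq:flat}, gives a set $S_2$ with $o\in S_2\subseteq B_\Gamma(r)$, $|S_2|\leq\eps^{-3}$, and
\[
\rho(S_2)\geq\frac{0.999}{1.001^2}\geq1-\frac1{125}.
\]
Thus $\lambda(S_2)\leq5/2\leq2^{4/3}$. Take $l=\lceil M/3\rceil+3b$, so that $\lambda(S_2)^l\leq\eps^{-5}2^{4M/9}$. Since $2r+1\leq2^{5b}$, Claim~\ref{cl:bisect} and \eqref{eq:second} give
\begin{equation}\label{eq:third}
h^*(2^l)\leq\eps^{-44}\,2^{(20\gamma-1/18)M}\leq\eps^{-44}\,2^{-M/20}.
\end{equation}

\medskip\noindent\emph{Step 4: Counting clusters.}
Let $\Lambda=B_\Gamma(2^{l-1})$. By \eqref{eq:growth} we have $|\Lambda|\geq\eps^{-4}n/8$. Let $Y$ be the number of $x\in\Lambda$ with $n\leq|K_x|<2n$. Each such vertex shares its cluster with fewer than $2n$ vertices, so
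\[
Y^2\leq2nY+\sum_{x,y\in\Lambda}\one\bigl(\mathcal D(\{x\},\{y\})\bigr).
\]
Taking expectations and using $\E Y^2\geq(\E Y)^2=d_N^2|\Lambda|^2$, we find that
\[
d_N^2\leq16\eps^4d_N+h^*(2^l).
\]
Since $d_N\geq\eps^2$, it follows that $h^*(2^l)\geq d_N^2/2\geq\eps^5$. Comparing with \eqref{eq:third} gives $2^{M/20}\leq\eps^{-49}$, that is, $M\leq980b$. This contradicts $M\geq1000b$, and \eqref{eq:goal} follows.
\end{proof}

It remains to prove Theorem~\ref{thm:twoarm}. For the next three lemmas, $G$ is unimodular and transitive, and $0<p<p_c$. We replace the martingale used in \cite{AKN87,Hut20a} by a Cauchy--Schwarz inequality for summed covariances.

Let $\xi$ be an auxiliary random object, independent of $\omega$, whose law is invariant under $\Aut(G)$. An \textbf{increasing field} is a family $f=(f_x)_{x\in V}$ of square-integrable functions of $(\omega,\xi)$ that are increasing in $\omega$ and satisfy $f_{gx}(g\omega,g\xi)=f_x(\omega,\xi)$ for all $g\in\Aut(G)$. For an edge $e$, let $\nabla_ef_x$ be the value of $f_x$ with $e$ open minus its value with $e$ closed. For increasing fields $f$ and $f'$, define
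\[
D_ef=\sum_x\nabla_ef_x,\qquad\langle f,f'\rangle=\sum_x\E\bigl[\Cov(f_o,f'_x\mid\xi)\bigr],\qquad\|f\|=\langle f,f\rangle^{1/2}.
\]
All terms in these sums are nonnegative.

\begin{lem}\label{lem:CS}
Increasing fields with finite norms satisfy $\langle f,f'\rangle\leq\|f\|\,\|f'\|$. Moreover, if $f,f^0,f^1,\ldots$ are increasing fields such that $D_ef\leq\sum_jD_ef^j$ almost surely for every edge $e$, then $\|f\|\leq\sum_j\|f^j\|$.
\end{lem}

\begin{proof}
Let $T_s$ be the Markov operator that keeps the state of each edge with probability $s$ and resamples it otherwise. Expansion in the $p$-biased Fourier basis (see \cite[Chapter 8]{OD14}) gives the standard identity
\[
\Cov(\varphi,\varphi')=p(1-p)\sum_e\int_0^1\E\bigl[T_s\nabla_e\varphi\cdot T_s\nabla_e\varphi'\bigr]\,2s\,ds
\]
for square-integrable functions $\varphi,\varphi'$ of $\omega$. Apply it conditionally on $\xi$, and put
\[
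F(y,z)=p(1-p)\sum_{e\ni z}\int_0^1\E\bigl[T_s\nabla_ef_y\cdot T_sD_ef'\bigr]\,s\,ds.
\]
Each edge has two endpoints, so $\langle f,f'\rangle=\sum_zF(o,z)$. The mass-transport principle now gives
\[
\langle f,f'\rangle=\sum_yF(y,o)=p(1-p)\sum_{e\ni o}\int_0^1\E\bigl[T_sD_ef\cdot T_sD_ef'\bigr]\,s\,ds.
\]
The right side is an $L^2$ inner product of nonnegative functions, and $T_s$ preserves order. The two assertions follow from the Cauchy--Schwarz and Minkowski inequalities.
\end{proof}

Fix $n\geq1$, and define the increasing field
\[
u_x=-\frac1{\max\{n,|K_x|\}}.
\]
The sum of $-u_x$ over a cluster $K$ is $\psi(|K|)$, where $\psi(t)=\min\{1,t/n\}$. This way of counting large clusters is also used in \cite[Section 4]{WY26}.

\begin{lem}\label{lem:u}
We have $\|u\|\leq62/\sqrt n$.
\end{lem}

\begin{proof}
For $k\geq1$, consider the increasing field
\[
v^{(k)}_x=\frac1k\bigl(1-e^{-|K_x|/k}\bigr)=\frac1k\,\P(x\conn\cG_k\mid\omega).
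\]
Given $\omega$, the events $\{o\conn\cG_k\}$ and $\{x\conn\cG_k\}$ are positively correlated. The law of total covariance and Lemma~\ref{lem:ghost} therefore give $\|v^{(k)}\|^2\leq4/k$.

Fix an edge $e$. If its endpoints are connected in $\omega\setminus\{e\}$, then $D_eu=0$. Otherwise, let $a_1\leq a_2$ be the sizes of their clusters in $\omega\setminus\{e\}$. Then
\[
D_eu=\psi(a_1)+\psi(a_2)-\psi(a_1+a_2)\leq\psi(a_1)\,\one(a_1+a_2>n).
\]
Summing $\nabla_ev_x^{(k)}$ over the smaller cluster alone gives
\[
D_ev^{(k)}\geq\frac{a_1}k\,e^{-a_1/k}\bigl(1-e^{-a_2/k}\bigr).
\]
If $a_1\leq n<a_1+a_2$, then $a_2>n/2$, and taking $k=n$ gives
\[
D_ev^{(k)}\geq e^{-1}(1-e^{-1/2})\,\psi(a_1)\geq\psi(a_1)/9.
\]
If $a_1>n$, take $k=2^jn\in[a_1,2a_1)$, which gives
\[
D_ev^{(k)}\geq\tfrac12e^{-1/2}(1-e^{-1/2})\geq1/9.
\]
Thus $D_eu\leq9\sum_{j\geq0}D_ev^{(2^jn)}$ in all cases. By Lemma~\ref{lem:CS},
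\[
\|u\|\leq\frac{18}{\sqrt n}\sum_{j\geq0}2^{-j/2}\leq\frac{62}{\sqrt n}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:glue}
For $x,y\in V$, let $\mathcal A_{xy}\subseteq\{x\conn y\}$ be an event that depends on $(\omega,\xi)$ and is increasing in $\omega$. Suppose that $f_x=\sum_y\one(\mathcal A_{xy})$ is an increasing field. Then
\[
\sum_y\P(\mathcal A_{oy})\,h_n(o,y)\leq\frac{62}{\sqrt n}\,\|f\|.
\]
\end{lem}

\begin{proof}
Fix $y$ and condition on $\xi$, and suppose that $\P(\mathcal A_{oy}\mid\xi)>0$. By the Harris inequality and Strassen's theorem, we can couple $\omega$ with a configuration $\omega'\supseteq\omega$ whose law is that of $\omega$ conditioned on $\mathcal A_{oy}$. All clusters of $\omega'$ are finite almost surely, and
\[
\sum_x\Cov\bigl(\one(\mathcal A_{oy}),u_x\mid\xi\bigr)=\P(\mathcal A_{oy}\mid\xi)\;\E\Bigl[\sum_x\bigl(u_x(\omega')-u_x(\omega)\bigr)\Bigm|\xi\Bigr].
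\]
Every summand on the right is nonnegative.

Suppose that $o$ and $y$ lie in distinct large clusters of $\omega$. Both of these are contained in the cluster $K'$ of $o$ in $\omega'$. Hence
\[
\sum_{x\in K'}\bigl(u_x(\omega')-u_x(\omega)\bigr)=\sum_{K}\psi(|K|)-\psi(|K'|)\geq2-1=1,
\]
where $K$ ranges over the clusters of $\omega$ inside $K'$. So the sum of conditional covariances is at least $\P(\mathcal A_{oy}\mid\xi)\,h_n(o,y)$. Averaging over $\xi$ and summing over $y$ gives $\sum_y\P(\mathcal A_{oy})h_n(o,y)\leq\langle f,u\rangle$. The result follows from Lemmas~\ref{lem:CS} and~\ref{lem:u}.
\end{proof}

To apply Lemma~\ref{lem:glue} we need connection events that are increasing and yet involve only clusters of size $O(m)$. Restricting the size of the cluster directly would destroy monotonicity. We instead delete an independent copy of the set of vertices connected to a ghost field. Deleting an independent cluster is a familiar device from differential inequalities for percolation \cite{AN84,AB87}.

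\begin{proof}[Proof of Theorem~\ref{thm:twoarm}]
Let $\omega^\circ$ be an independent copy of $\omega$, and let $\xi$ be the set of vertices connected to $\cG_m$ in $\omega^\circ$. For $x\notin\xi$, let $\tilde K_x$ be the cluster of $x$ in the restriction of $\omega$ to $V\setminus\xi$. For $x\in\xi$, let $\tilde K_x=\emptyset$.

The set $\xi$ can be found by exploring the clusters of the vertices of $\cG_m$ one after another, and this reveals only edges with an endpoint in $\xi$. Given $\xi$, the restrictions of $\omega$ and $\omega^\circ$ to $V\setminus\xi$ therefore have the same law. In the restriction of $\omega^\circ$, the cluster of $o$ is its full cluster if that avoids $\cG_m$, and is empty otherwise. It follows that
\begin{equation}\label{eq:law}
\E\bigl[\Phi(\tilde K_o)\bigr]=\E_p\bigl[\Phi(K_o)\,e^{-|K_o|/m}\bigr]
\end{equation}
for every nonnegative function $\Phi$ with $\Phi(\emptyset)=0$.

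Let $\mathcal A_{xy}=\{y\in\tilde K_x\}$. These events are increasing in $\omega$, and $f_x=|\tilde K_x|$ is square-integrable by \eqref{eq:law}. If $\mathcal A_{oy}$ and $\mathcal A_{xz}$ both occur and $x\notin\tilde K_o$, then they occur disjointly. The BK inequality, applied conditionally on $\xi$, gives
\[
\Cov\bigl(\one(\mathcal A_{oy}),\one(\mathcal A_{xz})\mid\xi\bigr)\leq\P\bigl(x,y,z\in\tilde K_o\mid\xi\bigr).
\]
Summing over $x,y,z$ and using \eqref{eq:law}, we obtain
\[
\|f\|^2\leq\E\bigl[|\tilde K_o|^3\bigr]=\E_p\bigl[|K_o|^3e^{-|K_o|/m}\bigr].
\]
Also $\P(\mathcal A_{oy})=\E_p[\one(o\conn y)e^{-|K_o|/m}]$ by \eqref{eq:law}. Thus \eqref{eq:twoarm} follows from Lemma~\ref{lem:glue}.

For the bound on neighbours, fix an $\Aut(G)$-orbit $\mathcal O$ of edges. The function $h_n$ takes a single value $h$ on $\mathcal O$, and every vertex is incident to the same number $s\geq1$ of edges of $\mathcal O$. Let $\mathcal A_{xy}$ be the event that $\{x,y\}$ is an open edge in $\mathcal O$. Then $\|f\|^2=2sp(1-p)$, and Lemma~\ref{lem:glue} gives $sph\leq62\sqrt{2sp/n}$. Hence $h\leq88/\sqrt{pn}$.
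\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (1), let $n=\lceil1/\delta\rceil\geq\Delta$. Obtain $p_c$-percolation from $p$-percolation by keeping each open edge independently with probability $p_c/p$. If $|K_o|\geq n$ at parameter $p$, then $o$ lies in an open tree with $n-1$ edges, and this tree is kept with probability $(1+\delta)^{-(n-1)}\geq e^{-1}$. Thus $\theta(p)\leq e\,\P_{p_c}(|K_o|\geq n)$, and Theorem~\ref{thm:main} applies.

For (2), we may assume that $p:=p_c(G')>p_c(G)$. The event $\{|K_o|\geq r\}$ is determined by the edges in the ball of radius $r$, so it has the same probability on $G$ and on $G'$. Therefore
\[
1-\frac{p_c(G)}{p}\leq\theta_G(p)\leq\P^G_p(|K_o|\geq r)=\P^{G'}_{p_c(G')}(|K_o|\geq r),
\]
and Theorem~\ref{thm:main} applies to $G'$.
\end{proof}

\begin{thebibliography}{99}
\footnotesize

\bibitem{AB87} M.~Aizenman and D.~J. Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.}, 108:489--526, 1987.

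\bibitem{AKN87} M.~Aizenman, H.~Kesten, and C.~M. Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.}, 111:505--531, 1987.

\bibitem{AN84} M.~Aizenman and C.~M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Statist. Phys.}, 36:107--143, 1984.

\bibitem{BLPS99} I.~Benjamini, R.~Lyons, Y.~Peres, and O.~Schramm. Critical percolation on any nonamenable group has no infinite clusters. \emph{Ann. Probab.}, 27:1347--1356, 1999.

\bibitem{BS96} I.~Benjamini and O.~Schramm. Percolation beyond $\Z^d$, many questions and a few answers. \emph{Electron. Comm. Probab.}, 1:71--82, 1996.

\bibitem{BK85} J.~van den Berg and H.~Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.}, 22:556--569, 1985.

\bibitem{Cerf15} R.~Cerf. A lower bound on the two-arms exponent for critical percolation on the lattice. \emph{Ann. Probab.}, 43:2458--2480, 2015.

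\bibitem{DCT16} H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.}, 343:725--745, 2016.

\bibitem{EH23} P.~Easo and T.~Hutchcroft. The critical percolation probability is local. arXiv:2310.10983, 2023.

\bibitem{HH21} J.~Hermon and T.~Hutchcroft. No percolation at criticality on certain groups of intermediate growth. \emph{Int. Math. Res. Not.}, 2021.

\bibitem{Hut16} T.~Hutchcroft. Critical percolation on any quasi-transitive graph of exponential growth has no infinite clusters. \emph{C. R. Math. Acad. Sci. Paris}, 354:944--947, 2016.

\bibitem{Hut20a} T.~Hutchcroft. Locality of the critical probability for transitive graphs of exponential growth. \emph{Ann. Probab.}, 48:1352--1371, 2020.

\bibitem{Hut20b} T.~Hutchcroft. Nonuniqueness and mean-field criticality for percolation on nonunimodular transitive graphs. \emph{J. Amer. Math. Soc.}, 33:1101--1165, 2020.

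\bibitem{KN24} G.~Kozma and S.~Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397, 2024.

\bibitem{Leder26} J.~Leder. $\theta(p_c)=0$ for Bernoulli bond percolation on $\Z^d$ in all dimensions $d\geq2$. Lean 4 formalization produced by Anthropic's Claude under the direction of J.~Leder, 2026.

\bibitem{LP16} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{OAIa} OpenAI. No percolation at criticality on quasi-transitive graphs. Preprint, github.com/openai/math, 2026.

\bibitem{OAIb} OpenAI. Nonuniqueness of percolation on nonamenable quasi-transitive graphs. Preprint, github.com/openai/math, 2026.

\bibitem{Poly26} Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher. arXiv:2612.24674, 2026.

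\bibitem{TT24} R.~Tessera and M.~Tointon. Balls in groups: volume, structure and growth. arXiv:2403.02485, 2024.

\bibitem{Timar06} \'A.~Tim\'ar. Percolation on nonunimodular transitive graphs. \emph{Ann. Probab.}, 34:2344--2364, 2006.

\bibitem{WY26} W.~Wu and S.~Yang. A new proof for $\theta(p_c)=0$. arXiv:2612.32129, 2026.

\end{thebibliography}

\end{document}
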